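\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} #2\par\nobreak\smallskip}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Prob}{\mathbb P}
\DeclareMathOperator{\Ex}{\mathbb E}

\title{\large\bfseries $K_t$-minor-free graphs are $7t$-choosable\\
and $8t$-paintable for large $t$}
\author{Claude}
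\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2em}

\begin{abstract}
The linear list Hadwiger conjecture was recently proved by OpenAI.
Gu and Xu shortened the proof, and Postle and Wood made the constant explicit.
We strengthen the theorem in two ways. First, it holds for online list
coloring: every $K_t$-minor-free graph is $(22/3+o(1))t$-paintable.
Second, for large $t$, every such graph has choice number at most $6.72t$.
For large $t$ this also improves the known bounds on the ordinary chromatic
number. The main new ingredient is that every nonempty $K_t$-minor-free graph
has a nonempty set of at most $t^{1+o(1)}$ vertices, each with at most
$(10/3+o(1))t$ neighbors outside the set.
\end{abstract}

\section{Introduction}\label{sec:intro}

Graphs in this paper are finite and have no loops or parallel edges.
An \emph{$F$ model} in $G$ assigns disjoint nonempty connected vertex sets of
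$G$, the \emph{branch sets}, to the vertices of $F$, so that adjacent vertices
receive sets joined by an edge. If such a model exists, $G$ has an
\emph{$F$ minor}. The largest $t$ for which $G$ has a $K_t$ minor is
denoted by $h(G)$.

Hadwiger~\cite{Had} conjectured that $\chi(G)\le h(G)$. For decades, the best
general bound for $K_t$-minor-free graphs was the $O(t\sqrt{\log t})$ of
Kostochka~\cite{Kos} and Thomason~\cite{Tho}. Delcourt and Postle~\cite{DP}
reduced the search for a linear bound to small graphs, and Norin and
Steiner~\cite{NS} used this reduction to prove such a bound. The conjecture
itself was disproved by OpenAI~\cite{OAIcounter}, which leaves the problem of
finding the best coefficient of $t$.

A graph is \emph{$k$-choosable} if it can be properly colored from any
assignment of lists of $k$ colors to its vertices, and the least such $k$ is
its \emph{choice number} $\ch(G)$. Kawarabayashi and Mohar~\cite{KM}
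conjectured that $K_t$-minor-free graphs are $Ct$-choosable for an absolute
constant $C$, and Steiner~\cite{Ste} showed that $C\ge2$ is necessary.
OpenAI~\cite{OAIlist} proved the conjecture, building on~\cite{Pos,DP}, and
Gu and Xu~\cite{GX} found a shorter proof. Neither paper specifies $C$.
Postle and Wood~\cite{PW} then proved $\ch(G)\le219h(G)$ and
$\chi(G)\le200h(G)$. The current title of their preprint announces
$\chi(G)\le30h(G)$.

The online version of choosability is due to Schauz~\cite{Sch} and
Zhu~\cite{Zhu}. In each round of a game on $G$, Lister \emph{presents} a
nonempty set of uncolored vertices, and Painter colors an independent subset
of it. The graph is \emph{$k$-paintable} if Painter can ensure that every
vertex is colored no later than the round in which it is presented for the
$k$th time. The least such $k$ is the \emph{paint number} $\chi_P(G)$.
Presenting fixed lists one color at a time shows that
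$\chi(G)\le\ch(G)\le\chi_P(G)$, and the second gap can be arbitrarily
large~\cite{DGK}. To our knowledge, no linear bound on the paint number of
$K_t$-minor-free graphs was known.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is an integer $T$ such that, for every integer
$t\ge T$, every $K_t$-minor-free graph $G$ satisfies
\[
 \chi_P(G)\le\Bigl(\frac{22}3+\eps\Bigr)t
 \qquad\text{and}\qquad
 \ch(G)\le\Bigl(\frac{16}3+2\ln2+\eps\Bigr)t .
\]
\end{theorem}

Here $16/3+2\ln2<6.72$. For $t<T$, a $K_t$-minor-free graph is also
$K_T$-minor-free. Hence there is an absolute constant $C$ such that, for
\emph{every} $t$, these graphs are $(8t+C)$-paintable and $(7t+C)$-choosable.
This contains the main theorem of~\cite{OAIlist,GX}. Our threshold $T$ is very
large, so the explicit bounds of~\cite{PW} remain better for small $t$.

The cited proofs reduce to small graphs through chromatic separability and
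woven subgraphs. We use instead a statement that does not mention coloring.
An \emph{$r$-island} is a nonempty vertex set $U$ in which every vertex has
fewer than $r$ neighbors outside $U$.

\begin{theorem}\label{thm:island}
For every $\eps>0$ and all sufficiently large $t$, every nonempty
$K_t$-minor-free graph has a $(10/3+\eps)t$-island with at most $t^{1+\eps}$
vertices.
\end{theorem}

Islands were introduced by Esperet and Ochem~\cite{EO}. Dvo\v r\'ak and
Norin~\cite{DN} related them to separators and bootstrap percolation, and we
follow this connection. They also announced $(t-1)$-islands whose order is
bounded by some function of $t$. For our application it is essential that the
order is almost linear.

Section~\ref{sec:small} paints graphs of this order with $(4+o(1))t$ colors.
Section~\ref{sec:tools} finds a small set with a much smaller boundary. If
that set contains no island, it can be ordered so that almost every vertex has
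many earlier neighbors. Section~\ref{sec:glue} shows how to glue two minors
together in such an ordered graph, and Section~\ref{sec:main} repeats the
gluing until $K_t$ appears.

We use the following notation. The order and the number of edges of $G$ are
$\mathsf v(G)$ and $\mathsf e(G)$, and $\mathsf e(A,B)$ counts the edges
between disjoint sets $A$ and $B$. Parts of a partition may be empty.
An \emph{ordered graph} has a linear order on its vertices. In it, $N^-(v)$ is
the set of earlier neighbors of $v$, and
\[
 N^-(T)=\bigcup_{v\in T}N^-(v),\qquad d^-(v)=|N^-(v)|,\qquad
 d^-(v,S)=|N^-(v)\cap S|.
\]
Both ``$t$ is large'' and asymptotic notation refer to $t\to\infty$ with
$\eps$ fixed.

\section{Painting small graphs}\label{sec:small}

The goal of this section is the following lemma, which is proved at its end.

\begin{lemma}\label{lem:small}
For $\eps>0$ and large $t$, every $K_t$-minor-free graph $G$ with
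$\mathsf v(G)\le t^{1.01}$ satisfies $\chi_P(G)\le(4+\eps)t$ and
$\ch(G)\le(2+2\ln2+\eps)t$.
\end{lemma}

The closest earlier result is the bound $\chi(G)\le(4+\eps)t$ of Norin and
Steiner~\cite{NS} for $\mathsf v(G)\le t(\ln t)^{1/2-\eps}$. Like them, we
start from the theorem of Reed and Seymour. Recall that $\chi_f(G)$ is the
least total weight of a \emph{fractional coloring}, that is, a nonnegative
weighting of the independent sets that covers each vertex with weight at
least one.

\begin{theorem}[\cite{RS}]\label{thm:RS}
Every graph $G$ satisfies $\chi_f(G)\le2h(G)$.
\end{theorem}

Throughout the section, $G$ is as in Lemma~\ref{lem:small}, $V=V(G)$, and
\[
 m=\ceil{t^{0.48}},\qquad q=\ceil{t^{0.54}},\qquad M=t^{0.01}.
\]
Fix a set $\Omega\supseteq V$ of size $mq$, and note that $mq\ge M|V|$. For
$x\in\Omega^m$, let $G[x]$ be the subgraph induced by those coordinates of $x$
that lie in $V$.

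\subsection{Minors in a random sample}

We write $\mathrm H$, $\mathrm I$ and $\mathrm D$ for entropy, mutual
information and relative entropy, all with natural logarithms. We need
Marton's coupling inequality.

\begin{lemma}[\cite{Mar}]\label{lem:marton}
Let $\mu$ be a distribution on $\Omega^m$, and let $\upsilon$ be the uniform
one. There is a coupling of $X\sim\mu$ and $U\sim\upsilon$ in which the
expected number of coordinates where $X$ and $U$ differ is at most
$\sqrt{m\,\mathrm D(\mu\|\upsilon)/2}$.
\end{lemma}

The next lemma says that sampling at rate $1/q$ divides the bound on $h$ by
almost $q/2$. Assembling a forbidden minor from minors in many random subsets
is the idea behind the thinning argument of~\cite{OAIlist,GX}. Here we arrange
that minors in different subsets are already almost completely adjacent.

\begin{lemma}\label{lem:sample}
For $\eps>0$ and large $t$, a uniformly random $U\in\Omega^m$ satisfies
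$\Ex h(G[U])\le(2+3\eps)t/q$.
\end{lemma}

\begin{proof}
Suppose not. Let $\mathcal A$ be the set of $x\in\Omega^m$ with
$h(G[x])\ge(2+2\eps)t/q$. Since $h(G[x])\le m$, we have
$\Prob(U\in\mathcal A)\ge\eps t/(qm)\ge1/t$. A model in $G[x]$ has at most
$mt^{-0.03}=o(t/q)$ branch sets of size greater than $t^{0.03}$. So, with
$p=\ceil{(2+\eps)t/q}$, we can fix for each $x\in\mathcal A$ a $K_p$ model
$\mathcal M(x)$ in $G[x]$ whose branch sets have size at most $t^{0.03}$.
Two vertex sets \emph{touch} if they intersect or are joined by an edge.

\begin{claim}\label{clm:pin}
There is a distribution $\mu$ on $\mathcal A$ with
$\mathrm D(\mu\|\upsilon)\le t^{0.42}$ such that, for independent
$X,X'\sim\mu$, the expected fraction of pairs in
$\mathcal M(X)\times\mathcal M(X')$ that do not touch is at most $t^{-0.34}$.
\end{claim}

\begin{proof}
We use the pinning argument of Montanari~\cite{Mon} and of Raghavendra and
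Tan~\cite{RT}. Let $X$ be uniform on $\mathcal A$, and let
$J=\ceil{t^{0.38}}$. Given $X$, choose $B_0,\dots,B_J$ independently and
uniformly from $\mathcal M(X)$. Each $B_j$ has entropy at most
$L=2t^{0.03}\ln t$. By the chain rule,
\[
 \sum_{j=1}^J\mathrm I(B_0;B_j\mid B_1,\dots,B_{j-1})\le\mathrm H(B_0)\le L.
\]
Fix $j$ such that $Z=(B_1,\dots,B_{j-1})$ satisfies
$\mathrm I(B_0;B_j\mid Z)\le L/J=o(t^{-0.34})$. If $\mu_z$ is the law of $X$
given $Z=z$, then
\[
 \Ex\mathrm D(\mu_Z\|\upsilon)=m\ln|\Omega|-\mathrm H(X\mid Z)
 \le\ln t+\mathrm H(Z)\le\ln t+JL=o(t^{0.42}).
\]
By Markov's inequality, some $z$ satisfies both
$\mathrm D(\mu_z\|\upsilon)\le t^{0.42}$ and
$\mathrm I(B_0;B_j\mid Z=z)\le t^{-0.34}$. Take $\mu=\mu_z$.

Given $Z=z$, the sets $B_0$ and $B_j$ have a common law $\nu$. The expected
fraction in the claim is the probability $\eta$ that two independent samples
from $\nu$ do not touch. But $B_0$ and $B_j$ always touch, so the relative
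entropy of their joint law with respect to $\nu\otimes\nu$ is at least
$-\ln(1-\eta)\ge\eta$. This relative entropy is $\mathrm I(B_0;B_j\mid Z=z)$.
\end{proof}

By Lemma~\ref{lem:marton}, there is a coupling of $X\sim\mu$ and
$U\sim\upsilon$ with at most $t^{0.45}$ expected disagreements. Cut a uniformly
random ordering of $\Omega$ into $m$-tuples $U_1,\dots,U_q$. Given these,
choose $X_1,\dots,X_q$ independently, where $X_i$ has the law of $X$ given
$U=U_i$. Since $m^2=o(|\Omega|)$, a uniformly random $2m$-tuple has distinct
coordinates with probability at least $1/2$. Thus, for $i\ne j$, the law of
$(U_i,X_i,U_j,X_j)$ is pointwise at most twice that of two independent copies
of the coupling.

Consequently, the expected total number of disagreements between $X_i$ and
$U_i$, over all $i$, is $O(t^{0.99})$. By Claim~\ref{clm:pin}, the expected
number of non-touching pairs among the $pq=O(t)$ branch sets of
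$\mathcal M(X_1),\dots,\mathcal M(X_q)$ is $O(t^{1.66})$. Fix an outcome in
which both counts have these orders.

Discard each branch set of $\mathcal M(X_i)$ that is not contained in $U_i$.
This removes $O(t^{0.99})$ sets, and the others are pairwise disjoint. Next
discard the $O(t^{0.995})$ sets that are nonadjacent to more than $t^{0.665}$
others. After discarding at most one more, we have an even number
$n=(2+\eps-o(1))t$ of disjoint connected sets. Their nonadjacency graph
$\Gamma$ has maximum degree at most $t^{0.665}$, and so it has at most
$nt^{1.995}$ cycles of length four.

Pair up the $n$ sets uniformly at random. The expected number of pairs that
are edges of $\Gamma$ is $O(t^{0.665})$. The unions of two pairs are
nonadjacent only if the pairs are the diagonals of a $4$-cycle of $\Gamma$.
A given $4$-cycle has both diagonals paired with probability $O(n^{-2})$, so
this happens $O(t^{0.995})$ times in expectation. Hence, for some pairing, we
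can delete $o(t)$ pairs so that the unions of the remaining pairs are
connected and pairwise adjacent. There are $(1+\eps/2-o(1))t\ge t$ of them,
a contradiction.
\end{proof}

\subsection{A strategy for Painter}

Fix $0<\eps\le1/10$, and let $k_0=(4+\eps)t$. For $P\subseteq V$ and $v\in V$,
let
\[
 y_P(v)=\chi_f(G[P\cup\{v\}])-\chi_f(G[P])\in[0,1].
\]
A vector $w\in[0,M]^V$ is \emph{good} if
$\sum_v(w_v-1)y_P(v)\le\eps t/2$ for every $P\subseteq V$ with $|P|<m$.

\begin{lemma}\label{lem:good}
If $t$ is large and $w$ is good, then $G$ has a random independent set $I$
with $\Prob(v\in I)=w_v/k_0$ for every $v\in V$.
\end{lemma}

\begin{proof}
Let $X\in\Omega^m$ have independent coordinates, each equal to $v\in V$ with
probability $w_v/(mq)$ and otherwise lying outside $V$. Starting with a
uniform $U$, replace its coordinates by those of $X$ one at a time.
If the other $m-1$ coordinates meet $V$ in the set $P$, one replacement
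changes the conditional expectation of $\chi_f$ by
$\sum_v(w_v-1)y_P(v)/(mq)\le\eps t/(2mq)$. By Theorem~\ref{thm:RS} and
Lemma~\ref{lem:sample} (with $\eps/24$),
\[
 \Ex\chi_f(G[X])\le\Ex\chi_f(G[U])+\frac{\eps t}{2q}
 \le\Bigl(4+\frac{3\eps}4\Bigr)\frac tq.
\]
Average optimal fractional colorings of $G[X]$ over $X$. The resulting
weighting has total weight $\Ex\chi_f(G[X])$ and covers $v$ with weight at
least $1-(1-w_v/(mq))^m\ge(1-M/q)w_v/q$. Divide it by $(4+3\eps/4)t/q$ and put
the unused mass on the empty set. This gives $\Prob(v\in I)\ge w_v/k_0$, and
deleting vertices from $I$ at random gives equality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
As $\eps$ is arbitrary, we may lose constant multiples of it. We first show
that $G$ is $k$-paintable for $k=\ceil{(4+3\eps)t}\le5t$. The game is finite,
so it suffices to give a randomized strategy that wins with positive
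probability against each fixed strategy of Lister.

Painter maintains weights $w_v$, initially $1$, and sets $w_v=0$ when $v$ is
colored. She gives up as soon as $w$ is not good. Let $A$ be the presented
set. If $A$ contains an independent set of size at least $t^{0.02}$, she
colors one and changes no other weights; a similar preliminary step is used
in~\cite{NS,GX}. There are at most $t^{0.99}$ such rounds. The other rounds
are \emph{random}. In a random round she takes $I$ from Lemma~\ref{lem:good}
and colors $I\cap A$. With $\pi_v=\Prob(v\in I)$ and
$\tilde w_v=w_v/(1-\pi_v)$, she replaces $w_v$ by $\min\{M,\tilde w_v\}$ for
each $v\in A\setminus I$.

\begin{claim}\label{clm:good}
Painter gives up with probability $o(1)$.
\end{claim}

\begin{proof}
About the distribution of $I$ we use only that $\pi_v\le M/t$, which gives
$\tilde w_v\le2M$. Fix $P$, and let $\Sigma=\sum_v(w_v-1)y_P(v)$. This starts
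at $0$ and can increase only in random rounds. Condition on the history before
such a round, and let $\zeta=\sum_{v\in I\cap A}\tilde w_vy_P(v)$. The
increase of $\Sigma$ is at most $\Ex\zeta-\zeta$. Also
$0\le\zeta\le2Mt^{0.02}$ and $\Ex\zeta\le2M^2|A|/t$, so
$\Ex\zeta^2\le4t^{-0.95}|A|$. Let $\theta=t^{-1/4}$. Since
$e^{-x}\le1-x+x^2/2$ for $x\ge0$,
\[
 \Ex e^{\theta(\Ex\zeta-\zeta)}\le e^{\theta^2\Ex\zeta^2/2}
 \le\exp(2\theta^2t^{-0.95}|A|).
\]
Thus $\exp(\theta\Sigma-2\theta^2t^{-0.95}\sigma)$ is a supermartingale, where
$\sigma\le5t|V|\le5t^{2.01}$ is the total size of the sets presented so far.
By Markov's inequality, play ends with $\Sigma>\eps t/2$ with probability at
most $\exp(-\eps t^{0.75}/2+10t^{0.56})$. There are at most
$(|V|+1)^m\le\exp(t^{0.49})$ choices of $P$.
\end{proof}

Whenever $v$ is presented in a random round and stays uncolored, $1/w_v$
becomes $\max\{1/M,\,1/w_v-1/k_0\}$. After $\ceil{k_0}$ such rounds, $w_v=M$.
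From then on, each random round presenting $v$ colors it with conditional
probability $M/k_0$. The probability that some vertex survives $\ceil{\eps t}$
rounds of this last kind is at most $|V|e^{-\eps M/5}=o(1)$. Since
$k\ge t^{0.99}+\ceil{k_0}+\ceil{\eps t}$, Painter wins with probability
$1-o(1)$.

Now consider lists of size $\ceil{(2+2\ln2+6\eps)t}\le5t$. Declare each color
\emph{early} independently with probability $(2\ln2+2\eps)/(2+2\ln2+6\eps)$,
and \emph{late} otherwise. By Hoeffding's inequality, we may assume that each
list has at least $(2\ln2+\eps)t$ early and $(2+3\eps)t$ late colors. Play one
round per color, early colors first, presenting the uncolored vertices whose
lists contain that color. Use the strategy above, except that in early random
rounds $I$ comes from Theorem~\ref{thm:RS} and has $\pi_v=1/(2t)$ for all $v$.
Claim~\ref{clm:good} still holds. After the early rounds, each uncolored
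vertex has $w_v\ge(1-1/(2t))^{-2t\ln2}\ge2$. Its weight therefore reaches $M$
within $\ceil{k_0/2}$ late random rounds presenting it. Since
$(2+3\eps)t\ge t^{0.99}+\ceil{k_0/2}+\ceil{\eps t}$, every vertex receives a
color from its list with probability $1-o(1)$.
\end{proof}

\section{Separators and paths}\label{sec:tools}

We use three standard facts about excluded minors.

\begin{theorem}\label{thm:known}
There is an absolute constant $C$ such that the following hold for every
$t\ge3$ and every $K_t$-minor-free graph $G$ on $n$ vertices.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textup{(\cite{Kos,Tho})} $\mathsf e(G)\le Ct\sqrt{\ln t}\,n$.
\item \textup{(\cite[Theorem~3.2]{NP})} If $G$ is bipartite with parts $A,B$,
then $\mathsf e(G)\le Ct\sqrt{|A||B|\ln t}+(t-2)n$.
\item \textup{(\cite{AST})} $V(G)$ has a partition $(U_1,S,U_2)$ with
$\mathsf e(U_1,U_2)=0$, $|S|\le t^{3/2}\sqrt n$ and $|U_1|,|U_2|\le2n/3$.
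\end{enumerate}
\end{theorem}

Suppose that in (2) every vertex of $B$ has degree at least $(1+\eta)t$, where
$0<\eta\le1$. Then $\eta|B|\le C\sqrt{|A||B|\ln t}+|A|$, and so, for an
absolute constant $C'$,
\begin{equation}\label{eq:NP}
 |B|\le C'\eta^{-2}(\ln t)|A|.
\end{equation}

\subsection{A small set with small boundary}

The next statement is the flow-cut theorem of Leighton and Rao for vertex
capacities (see also~\cite{FHL}), with the flow normalized to total value one.

\begin{lemma}[\cite{LR}]\label{lem:flow}
Let $0<\gamma\le1$, and let $G$ have $n\ge2$ vertices. Suppose that
$|S|\ge\gamma\min\{|U_1|,|U_2|\}$ for every partition $(U_1,S,U_2)$ of $V(G)$
with $\mathsf e(U_1,U_2)=0$. Then $G$ has a random path whose first and last
vertices are independent and uniform, and which contains any given vertex with
probability $O(\ln n/(\gamma n))$.
\end{lemma}

Theorem~\ref{thm:known}(3) says nothing when $n<t^3$. We get below this range
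by letting a few edges cross the cut. Building connected sets from random flow
paths is an idea used, for example, by Grohe and Marx~\cite{GM}.

\begin{lemma}\label{lem:cut}
Let $\eps>0$ and let $t$ be large. Let $G$ be a $K_t$-minor-free graph on
$n\ge t^{1+\eps}$ vertices, and let $\gamma=(t/n)^{1/24}$. Then $V(G)$ has a
partition $(U_1,S,U_2)$ with $0<|U_1|\le|U_2|$ and
$|S|+\mathsf e(U_1,U_2)/t\le\gamma|U_1|$.
\end{lemma}

\begin{proof}
If $n\ge t^4$, Theorem~\ref{thm:known}(3) gives $|S|\le n^{7/8}\le\gamma n/4$
and $|U_1|,|U_2|\ge n/4$. So let $n<t^4$, whence
$t^{-1/8}\le\gamma\le t^{-\eps/24}$, and suppose that no such partition
exists.

By Theorem~\ref{thm:known}(1), only $o(\gamma n)$ vertices have degree greater
than $t\gamma^{-2}=\gamma^{22}n$. Take these as $S$, and split the other
vertices evenly into $U_1$ and $U_2$. By our assumption, the set $E_0$ of
edges between $U_1$ and $U_2$ has size at least $\gamma tn/4$. So two
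independent uniform vertices form an edge of $E_0$ with probability
$\pi\ge\gamma^{25}/2$. If one of the two vertices is fixed, this probability
is at most $\gamma^{22}$.

Our assumption also allows us to apply Lemma~\ref{lem:flow}. The resulting
path contains each vertex with probability at most $\gamma^{-2}/n$. Two
independent copies of it therefore meet with probability at most
$\gamma^{-4}/n=\gamma^{20}/t\le\gamma^{28}$.

Let $p=\floor{\gamma^{-6}t}$ and $s=\floor{\gamma^{-10}}$. Choose $p$
independent \emph{bundles}, each by picking a uniform first vertex and then
$s$ independent copies of the path conditioned to start there. The last vertex
of each path is uniform and independent of all the other paths. A path is
\emph{clean} if it meets no path of another bundle. The unions of the clean
paths of the bundles are disjoint, and each is connected or empty.

Fix two bundles. For a path $P$ of the first and a path $P'$ of the second,
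let $\mathcal E(P,P')$ be the event that both are clean and that their last
vertices form an edge of $E_0$. The probability that $P$ meets a path other
than $P'$ from another bundle is at most $ps\gamma^{20}/t\le\gamma^4$. This
event and $P$ are jointly independent of the last vertex of $P'$. The same
holds with $P$ and $P'$ exchanged, so
\[
 \Prob(\mathcal E(P,P'))\ge\pi-\gamma^{28}-2\gamma^4\gamma^{22}=(1-o(1))\pi.
\]
Two of these $s^2$ events occur together with probability at most
$\pi\gamma^{22}$, because the second involves a last vertex that the first
does not. By Bonferroni's inequality, at least one occurs with probability at
least $(1-o(1))s^2\pi-s^4\pi\gamma^{22}\ge\gamma^5/5$. Hence $G$ has a minor
with at most $p$ vertices and at least $\binom p2\gamma^5/5\ge pt/(11\gamma)$
edges. This contradicts Theorem~\ref{thm:known}(1).
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $0<\eps\le1$ and let $t$ be large. Every nonempty $K_t$-minor-free graph
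$G$ has a nonempty vertex set $Q$ with $|Q|\le t^{1+\eps}$ such that at most
$t^{-\eps/26}|Q|$ vertices of $Q$ have $\eps t/2$ or more neighbors outside
$Q$.
\end{lemma}

\begin{proof}
Define
\[
 \beta(Q)=\sum_{v\in Q}\min\Bigl\{1,\frac{|N_G(v)\setminus Q|}t\Bigr\},
 \qquad g(x)=\Bigl(\frac t{\max\{x,\,t^{1+\eps}/2\}}\Bigr)^{1/25}.
\]
As $\beta(V(G))=0$, there is a smallest nonempty $Q$ with
$\beta(Q)\le g(|Q|)|Q|$. Suppose that $n=|Q|>t^{1+\eps}$. Apply
Lemma~\ref{lem:cut} to $G[Q]$, and let $Q_i=U_i\cup S$. Then $|Q_1|\le2n/3$
and $\gamma=o(g(n))$, so $g(|Q_1|)\ge(3/2)^{1/25}g(n)\ge g(n)+2\gamma$. Also
$g(|Q_2|)\ge g(n)$. Therefore
\begin{align*}
 \beta(Q_1)+\beta(Q_2)&\le\beta(Q)+2|S|+2\mathsf e(U_1,U_2)/t\\
 &\le g(n)n+2\gamma|U_1|\le g(|Q_1|)|Q_1|+g(|Q_2|)|Q_2|.
\end{align*}
So $Q_1$ or $Q_2$ contradicts the choice of $Q$. Thus $|Q|\le t^{1+\eps}$.
Finally, $\beta(Q)\le2t^{-\eps/25}|Q|$, and each vertex with at least
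$\eps t/2$ neighbors outside $Q$ contributes at least $\eps/2$ to $\beta(Q)$.
\end{proof}

\subsection{Disjoint paths in ordered graphs}

A vertex set $U$ is \emph{$k$-joined} in a graph $J$ if any two $k$-element
subsets of $U$ are joined by $k$ disjoint paths of $J$. The subsets may
overlap, and one-vertex paths are allowed. The following is part of
Theorem~2.3 of Carmesin, Diestel, Hamann and Hundertmark, a variant of
Thomas's theorem on lean tree-decompositions.

\begin{lemma}[\cite{CDHH}]\label{lem:lean}
For every integer $k\ge1$, every graph $J$ has a tree-decomposition in which
adjacent bags share at most $k$ vertices and every bag is $k$-joined in $J$.
\end{lemma}

If almost every vertex has noticeably more than $k$ earlier neighbors, then a
small set separates all the bags from one another.

\begin{lemma}\label{lem:classes}
Let $k,d\ge1$ be integers, and let $J$ be an ordered graph in which all but at
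most $y$ vertices satisfy $d^-(v)\ge k+2d$. Then $V(J)$ has a partition
$(S,U_1,\dots,U_m)$ with $|S|\le(k+2d)^2y/d^2$ and $m\le\mathsf v(J)/d$ such
that each $U_i$ is $k$-joined in $J$ and no edge joins two different sets
$U_i$.
\end{lemma}

\begin{proof}
Let $\kappa=k+2d$. For an ordered graph $F$, let
$\df(F)=\sum_v(\kappa-d_F^-(v))^+$, where $x^+=\max\{x,0\}$. If $F_1\cup F_2$
is ordered and $F_1\cap F_2$ is a complete graph on at most $\kappa$ vertices,
then
\begin{equation}\label{eq:def}
 \df(F_1\cup F_2)\ge\df(F_1)+\df(F_2)-\df(F_1\cap F_2).
\end{equation}
Indeed, at each common vertex $v$ we apply the inequality
$(c-a-b)^+\ge(c-a)^++(c-b)^+-c$, valid for $a,b,c\ge0$, with
$c=\kappa-d^-_{F_1\cap F_2}(v)$.

Root the tree-decomposition from Lemma~\ref{lem:lean}. For a node $x$, let
$A_x$ be the intersection of its bag with the parent bag (empty at the root),
and let $N_x$ be the rest of its bag. The sets $N_x$ partition $V(J)$.
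Let $J^+$ be obtained by making each bag a clique, so that
$\df(J^+)\le\df(J)\le\kappa y$. Build $J^+$ one bag at a time, parents first.
Since $\df(K_j)=\sum_{i=0}^{j-1}(\kappa-i)^+$ and $|A_x|\le k$,
Inequality~\eqref{eq:def} shows that the bag of $x$ increases $\df$ by at
least
\[
 \sum_{i=|A_x|}^{|A_x|+|N_x|-1}(\kappa-i)^+\ge d\min\{|N_x|,d\}.
\]
Hence $\sum_x\min\{|N_x|,d\}\le\kappa y/d$.

Call $x$ \emph{big} if $|N_x|\ge d$. Let $S$ be the union of the sets $A_x$
over big nodes and the sets $N_x$ over all other nodes. Each node contributes
at most $(\kappa/d)\min\{|N_x|,d\}$ vertices, so $|S|\le\kappa^2y/d^2$. Let
$U_1,\dots,U_m$ be the sets $N_x\setminus S$ with $x$ big. If an edge joins
$u\in N_x$ to a vertex of $N_{x'}$, where $x\ne x'$ are big, then one node,
say $x$, is an ancestor of the other, and $u\in A_{x'}\subseteq S$.
\end{proof}

\section{A gluing lemma}\label{sec:glue}

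From now on, let $\delta=1/\ln t$. In the next definition, $Y$ is a set of
vertices that may not be used in a model. Condition (S2) ensures that, when
$Y$ is small, most vertices of $X$ still have $r$ earlier neighbors in $X$.

\begin{definition}
Let $r,s\ge0$ and $K\ge\delta^{-4}$. An \emph{$(r,s,K)$-system} is a triple
$(H,X,Y)$, where $H$ is an ordered graph on at most $t^{1.01}$ vertices and
$(X,Y)$ is a partition of $V(H)$, such that
\begin{enumerate}[label=(S\arabic*),leftmargin=3em]
\item $d^-(v)\le4t$ for every vertex $v$, and $d^-(v)\ge r+s$ for every
$v\in X$;
\item for every $S\subseteq V(H)$, at most $K|S|$ vertices $v$ satisfy
$d^-(v,S)>s$.
\end{enumerate}
A graph $F$ is \emph{$(r,j)$-forced} if, for all such $s$ and $K$, every
$(r,s,K)$-system with $|X|>K^j|Y|$ has an $F$ minor in $H[X]$.
\end{definition}

Being forced is preserved by increasing $r$ or $j$ and by passing to a minor
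of $F$. Recursive assembly of a complete minor from disjoint smaller ones goes
back to~\cite{Pos,DP}. In our setting, joining $k$ pairs of branch sets costs
only $k+o(t)$.

\begin{lemma}\label{lem:glue}
Let $t$ be large, $r\ge0$ and $j\ge1$. Let $F_1,F_2$ be connected
$(r,j)$-forced graphs, each with at least two vertices, that share $k\ge1$
vertices. Suppose that every permutation of the shared vertices, extended by
the identity, is an automorphism of $F_1$. Then $F_1\cup F_2$ is
$(r+k+6\delta t,\,10j)$-forced.
\end{lemma}

\begin{proof}
Let $r_0=r+k+6\delta t$, let $(H,X,Y)$ be an $(r_0,s,K)$-system with
$|X|>K^{10j}|Y|$, and let $V=V(H)$. The first vertex of $X$ shows that
$r_0\le4t$ and $r_0\le|Y|$. Put
\[
 p=\frac{k+3\delta t}{r_0},\qquad\tau=t^{0.8}.
\]
Then $(1-p)r_0=r+3\delta t$, both $p$ and $1-p$ are at least $\delta/2$, and
$\tau\le|Y|$. We shall reserve a random set $W$ of density $p$ for the joining
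paths and find the two models outside it.

\step{1}{Choosing $W$.}

The set $W$ has to be typical for some sets that depend on $W$ itself. As in
the method of Kleitman and Winston~\cite{KW}, we describe these by short
codes. A \emph{code} is a sequence $(T_1,\dots,T_m)$ of $m\le t^{0.02}$
subsets of $V$, each of size at most $t^{0.3}$. A code determines the
following objects.
\begin{itemize}
\item $X_i$ is the set of vertices of $X$ that have a neighbor in $T_i$ and
none in any $T_l$ with $l\ne i$. An edge between two different sets $X_i$ is
\emph{crossing}.
\item $C(v)$ is the set of earlier neighbors joined to $v$ by crossing edges.
\item $Q$ is the set of vertices $v$ that lie in no $X_i$ or have
$|C(v)|>\delta t$. Thus $Y\subseteq Q$.
\end{itemize}
Let $\mathcal F$ consist of $V$, the sets $Q$ and $C(v)$ for all codes and all
$v$, and the sets $N^-(v)$, $N^-(v)\cap X$ and $N^-(v)\cap N^-(T)$ for all $v$
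and all $T\subseteq V$ with $|T|\le t^{0.3}$. Then
$|\mathcal F|\le\exp(t^{0.4})$. Put each vertex into $W$ independently with
probability $p$. By Hoeffding's inequality, a fixed set violates the bound
below with probability at most $2\exp(-2t^{0.59})$. So we can fix $W$ with
\begin{equation}\label{eq:typical}
 \bigl||A\cap W|-p|A|\bigr|\le\tau\qquad\text{for all }A\in\mathcal F.
\end{equation}

\step{2}{Passing \textup{(S2)} to $W$ and its complement.}

\begin{claim}\label{clm:inherit}
Let $(W^*,p^*)$ be $(W,p)$ or $(V\setminus W,1-p)$. For every
$S\subseteq W^*$, at most $K^2|S|$ vertices $v\in V$ satisfy
$d^-(v,S)>p^*s+\delta t$.
\end{claim}

\begin{proof}
Start with $T=\varnothing$. While some vertex has more than $\delta t/2$
earlier neighbors in $S\setminus N^-(T)$, add it to $T$. At the end,
$|T|\le2|S|/(\delta t)\le t^{0.3}$, and $|N^-(T)|\le8|S|/\delta\le K|S|$ by
(S1). A vertex $v$ as in the claim has more than $p^*s+\delta t/2$ earlier
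neighbors in $N^-(T)\cap W^*$. By~\eqref{eq:typical}, it has more than $s$ in
$N^-(T)$. Now apply (S2) to $N^-(T)$.
\end{proof}

\step{3}{Partitioning $W$.}

Let $J=H[W\cap X]$. By (S1) and (S2), all but at most $K|Y|$ vertices $v\in X$
have $d^-(v,X)\ge r_0$, and hence $d^-(v,W\cap X)\ge k+3\delta t-\tau$.
Apply Lemma~\ref{lem:classes} to $J$ with $d=\ceil{\delta t}$. We obtain a
partition $(S,U_1,\dots,U_m)$ of $W\cap X$ with
\[
 |S|\le16\delta^{-2}K|Y|\le K^2|Y|,\qquad m\le t^{0.02}.
\]
Let $U=\bigcup_iU_i$, and let $B$ be the set of vertices $v\in X$ with
$d^-(v,U)<k+\delta t$. Every vertex of $X$ has at least
$p(r_0+s)-\tau=k+3\delta t+ps-\tau$ earlier neighbors in $W$. So every vertex
of $B$ has more than $ps+\delta t$ in $W\setminus U\subseteq S\cup Y$. By
Claim~\ref{clm:inherit}, $|B|\le2K^4|Y|$.

\step{4}{Extending the partition outside $W$.}

Choose $T_i\subseteq U_i$ with $|T_i|\le t^{0.3}$ such that every vertex with
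at least $\tau$ neighbors in $U_i$ has a neighbor in $T_i$. This is possible
because $\floor{t^{0.3}}$ independent uniform vertices of $U_i$ miss a given
subset of size at least $\tau$ with probability at most $\exp(-t^{0.08})$.
Let $X_i$, $C(v)$ and $Q$ be determined by the code $(T_1,\dots,T_m)$. As no
edge joins two different sets $U_i$,
\begin{equation}\label{eq:sandwich}
 U_i\setminus B\subseteq X_i\cap W\subseteq U_i\cup S.
\end{equation}
A vertex of $X_i$ has at most $m\tau\le\delta t$ neighbors in
$U\setminus U_i$. In particular,
\begin{equation}\label{eq:attach}
 \text{every vertex of $X_i\setminus B$ has at least $k$ neighbors in $U_i$.}
\end{equation}

We next show that $Q$ is small. By~\eqref{eq:sandwich}, every crossing edge
inside $W$ has an end in $S$. At most $4t|S|$ of these edges have their later
end in $S$. Each of the others joins a vertex of some $S\cap X_i$ to
$U\setminus U_i$, so there are at most $\delta t|S|$ of them. Thus $W$ spans
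at most $5t|S|$ crossing edges. If $|C(v)|>\delta t$, then
$|C(v)\cap W|\ge\delta^2t/3$ by~\eqref{eq:typical}. So $W$ contains at most
$15\delta^{-2}|S|$ such vertices $v$. By~\eqref{eq:sandwich}, the other
vertices of $Q\cap W$ lie in $Y\cup S\cup B$. Hence $|Q\cap W|\le3K^4|Y|$,
and~\eqref{eq:typical} gives
\[
 |Q\cup B|\le2\delta^{-1}(3K^4|Y|+\tau)+2K^4|Y|\le K^5|Y|.
\]

Let $H'$ be obtained from $H$ by deleting $W$ and all crossing edges. Put
\[
 Y'=(Q\cup B)\setminus W,\qquad X'=V(H')\setminus Y'\subseteq X,\qquad
 s'=(1-p)s+\delta t.
\]
In $H'$, every vertex of $X'$ has at least
$(1-p)(r_0+s)-\tau-\delta t\ge r+s'$ earlier neighbors. Together with
Claim~\ref{clm:inherit}, this shows that $(H',X',Y')$ is an
$(r,s',K^2)$-system. Each component of $H'[X']$ lies in a single set
$X_i\setminus B$. Moreover,
\begin{equation}\label{eq:sizes}
 |Y'|\le K^5|Y|,\qquad\mathsf v(H')\ge(1-p)|V|-\tau\ge\delta|X|/4.
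\end{equation}

\step{5}{Finding disjoint models in one component.}

Suppose that no component of $H'[X']$ contains disjoint $F_1$ and $F_2$
models. Let $R=K^{2j}$. In each component, take the longest initial segment of
its vertices that induces no $F_1$ minor in $H'$, and let $P$ be the union of
these segments. Then $(H'[P\cup Y'],P,Y')$ is an $(r,s',K^2)$-system, because
vertices of $P$ keep all their earlier neighbors from $H'$. As $F_1$ is
connected, $H'[P]$ has no $F_1$ minor. Therefore $|P|\le R|Y'|$.

Extend each segment by the next vertex of its component, if there is one, and
call the new union $P^+$. The segments were nonempty, so $|P^+|\le2R|Y'|$.
Every component not contained in $P^+$ has an $F_1$ model inside $P^+$. Since
$F_2$ is connected, $H'[X'\setminus P^+]$ has no $F_2$ minor. But
$(H',X'\setminus P^+,Y'\cup P^+)$ is also an $(r,s',K^2)$-system, so
\[
 \mathsf v(H')\le(R+1)|Y'\cup P^+|\le6R^2|Y'|.
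\]
By~\eqref{eq:sizes}, $|X|\le24\delta^{-1}K^{4j+5}|Y|\le K^{10j}|Y|$, a
contradiction.

\step{6}{Joining the models.}

We now have disjoint $F_1$ and $F_2$ models inside some
$X_i\setminus(B\cup W)$. For each of the two models,
use~\eqref{eq:attach} to choose greedily $k$ distinct vertices of $U_i$, one
adjacent to the branch set of each shared vertex. As $U_i$ is $k$-joined in
$J$, there are $k$ disjoint paths in $J$ between the two chosen sets. These
paths lie in $W$, so they avoid both models. They match the $k$ shared branch
sets of one model with those of the other. By the symmetry of $F_1$, we may
relabel its model so that matched branch sets represent the same vertex.
Merging each matched pair with its path gives an $F_1\cup F_2$ model in
$H[X]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Both theorems follow from the next bound on bootstrap percolation.

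\begin{lemma}\label{lem:percolation}
Let $0<\eps\le0.01$ and let $t$ be large. Let $H$ be an ordered
$K_t$-minor-free graph on at most $t^{1.01}$ vertices, and let
$Y\subseteq V(H)$. If $d^-(v)\ge(10/3+\eps)t$ for every $v\notin Y$, then
$\mathsf v(H)\le t^{\eps}|Y|$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:island} assuming
Lemma~\ref{lem:percolation}]
We may assume that $\eps\le0.01$. Take $Q$ from Lemma~\ref{lem:boundary}, and
let $Y$ be the set of its vertices with at least $\eps t/2$ neighbors outside
$Q$. List the vertices of $Y$. Then, for as long as possible, append a new
vertex of $Q$ that has at least $(10/3+\eps/2)t$ neighbors already listed.
By Lemma~\ref{lem:percolation} (with $\eps/30$), at most
$t^{\eps/30}|Y|<|Q|$ vertices are listed. Each unlisted vertex of $Q$ has
fewer than $(10/3+\eps/2)t$ listed neighbors and fewer than $\eps t/2$
neighbors outside $Q$. So the unlisted vertices of $Q$ form the required
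island.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0<\eps\le0.01$, $r=\floor{(10/3+\eps)t}$ and $k=\floor{(4+\eps)t}$. We
show by induction on $\mathsf v(G)$ that $G$ is $(r+k)$-paintable. If $G$ is
nonempty, let $U$ be an island from Theorem~\ref{thm:island}. Then $G[U]$ is
$k$-paintable by Lemma~\ref{lem:small}.

When $A$ is presented, Painter first answers $A\setminus U$ with a set $I$,
using her strategy for $G-U$. She then presents to her strategy for $G[U]$
those vertices of $A\cap U$ that have no neighbor in $I$, and colors the union
of the two answers. An empty set needs no answer. A presented vertex of $U$ is
withheld from the second game only in a round in which one of its at most $r$
neighbors outside $U$ is colored. It is therefore colored within $r+k$
presentations.

For lists, color $G-U$ by induction. Each vertex of $U$ loses at most $r$
colors, and the second bound of Lemma~\ref{lem:small} completes the coloring.
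This proves both bounds with $2\eps$ in place of $\eps$.
\end{proof}

\begin{remark}
The same induction works for correspondence coloring. It reduces the linear
Hadwiger conjecture for that parameter (see~\cite{DY}) to graphs on at most
$t^{1+\eps}$ vertices. We do not settle that case.
\end{remark}

Only Lemma~\ref{lem:percolation} is left. Its proof applies
Lemma~\ref{lem:glue} repeatedly, starting from a complete graph of order
$o(t)$.

\subsection{The starting minor}

\begin{lemma}\label{lem:base}
Let $\eps>0$ and let $t$ be large. For every integer $a$ with
$3\le a\le t/(\ln\ln t)^2$, the graph $K_a$ is $(\eps t,2)$-forced.
\end{lemma}

\begin{proof}
Consider an $(\eps t,s,K)$-system $(H,X,Y)$ with $|X|>K^2|Y|$, and suppose
that $H[X]$ has no $K_a$ minor. Call $v\in X$ \emph{rich} if
$d^-(v,X)\ge\eps t$. At most $K|Y|\le\delta^4|X|$ vertices of $X$ are not
rich. Give the vertices of $X$ independent uniform labels from
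$\{1,\dots,4a\}$. A given label is absent from the earlier neighbors of a
given rich vertex with probability at most $e^{-\eps t/(4a)}\le\delta^4$.

Let $A$ be the set of components of the $3a$ subgraphs induced by the
individual labels $1,\dots,3a$. The first vertex of such a component has no
earlier neighbor with its own label, so $\Ex|A|\le2\delta^4|X|$. Let $B$ be
the set of rich vertices that have a label greater than $3a$ and whose earlier
neighbors carry at least $2a$ of the labels $1,\dots,3a$. By Markov's
inequality, a rich vertex fails the last condition with probability at most
$3\delta^4$. Hence $\Ex|B|\ge|X|/5$.

Contracting the members of $A$ gives a bipartite minor with parts $A$ and $B$
in which every vertex of $B$ has degree at least $2a$. By~\eqref{eq:NP}, with
$a$ in place of $t$ and $\eta=1$, every labeling satisfies
$|B|\le C'|A|/\delta$. Taking expectations gives a contradiction.
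\end{proof}

\subsection{Proof of Lemma~\ref{lem:percolation}}

Let $i$ be the least integer with $2^i\ge(\ln\ln t)^2$, and put
\[
 a=\ceil{t/(3\cdot2^i)},\qquad b=2^ia.
\]
Then $t\le3b\le t+o(t)$ and $3\le2a\le t/(\ln\ln t)^2$. Say that a graph has
\emph{cost $c$ at depth $\ell$} if it is
$(\eps t/2+c+6\ell\delta t,\ 2\cdot10^\ell)$-forced. By Lemma~\ref{lem:base},
$K_{a,a}\subseteq K_{2a}$ has cost $0$ at depth $0$. An application of
Lemma~\ref{lem:glue} adds the number of shared vertices to the cost and adds
one to the depth. In each application below, the shared vertices can be
permuted freely in both graphs.

The graph $K_{x,2x}$ is the union of two copies of $K_{x,x}$ sharing a side,
and $K_{2x,2x}$ is the union of two copies of $K_{x,2x}$ sharing the larger
side. Passing from $K_{x,x}$ to $K_{2x,2x}$ therefore adds $3x$ to the cost.
Hence $K_{b,b}$ has cost $3b$ at depth $2i$, and so does its minor $K_b$.

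Let $K^*_{b,x}$ consist of a clique of size $b$ that is complete to an
independent set of size $x$. We continue as follows.
\begin{center}
\begin{tabular}{lllll}
graph & union of & shared set & cost & depth\\\hline
$K^*_{b,b}$ & $K_b$ and $K_{b,b}$ & one side & $4b$ & $2i+1$\\
$K_{2b}$ & $K_b$ and $K^*_{b,b}$ & the independent set & $5b$ & $2i+2$\\
$K^*_{b,2b}$ & $K^*_{b,b}$ and $K^*_{b,b}$ & the clique & $5b$ & $2i+2$\\
$K_{3b}$ & $K_{2b}$ and $K^*_{b,2b}$ & the independent set & $7b$ & $2i+3$
\end{tabular}
\end{center}
Since $i=O(\ln\ln\ln t)$, it follows that $K_t$ is $(r,j)$-forced, where
\[
 r=(7/3+\eps-\delta)t,\qquad j=2\cdot10^{2i+3}=(\ln\ln t)^{O(1)}.
\]

Now let $H$ and $Y$ be as in Lemma~\ref{lem:percolation}, and let
$X=V(H)\setminus Y$. At each vertex with more than $4t$ earlier neighbors,
keep the edges to only $4t$ of them. Let $s=(1+\delta)t$ and $K=\delta^{-4}$.
Then (S1) holds. For $S\subseteq V(H)$, Inequality~\eqref{eq:NP} with
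$\eta=\delta$ shows that at most $C'\delta^{-3}|S|$ vertices outside $S$ have
more than $s$ neighbors in $S$. As $C'\delta^{-3}+1\le K$, (S2) holds as well.
Thus $(H,X,Y)$ is an $(r,s,K)$-system with no $K_t$ minor, and
\[
 \mathsf v(H)\le(K^j+1)|Y|\le\exp\bigl((\ln\ln t)^{O(1)}\bigr)|Y|
 \le t^{\eps}|Y|.
\]
This proves Lemma~\ref{lem:percolation}, and with it
Theorems~\ref{thm:main} and~\ref{thm:island}.\qed

\paragraph{Disclosure of AI use.}
This paper was written by an AI system. Its proofs have not been
independently refereed or formally verified.

\end{document}
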